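# The minimax rate for estimating surface area and other functionals of a support boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax rate for estimating the surface area of a set from a uniform sample, in every dimension and for every Hölder smoothness $\beta>1$, without logarithmic gaps. Under the rolling ball condition the rate is $n^{-3/4}$ in the plane and $n^{-11/18}$ in space. This disproves, in every dimension, the conjecture that surface area can be estimated as fast as volume. The result follows from a theorem giving the minimax rate for all non-degenerate functionals $\int\Phi(x,g,\dots,D^kg)\,dx$ in the Poisson boundary model. We also construct exactly unbiased estimators of $\int\Phi(x,g)\,dx$ at the optimal rate for every $\beta>0$, removing the restriction $\beta\le1$ of Reiß and Wahl.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent and uniform on an unknown compact set $S\subset\mathbb R^D$, $D\ge2$. How well can one estimate the surface area $|\partial S|$? The standard assumption is the *rolling ball condition*: every boundary point is touched by a ball of radius $r_0$ inside $S$ and by one outside $S$.

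### Previous results

For the volume of $S$, the minimax rate under this condition is $n^{-(D+3)/(2D+2)}$. This was proved by Arias-Castro, Pateiro-López and Rodríguez-Casal [2], following [12, 9, 4]. They ask for the corresponding result for the perimeter.

For the perimeter of a smooth planar convex set, the rate $n^{-2/3}$ goes back to Rényi and Sulanke [18]. Under the rolling ball condition, the best published rate I know of is $n^{-2/(D+1)}$, up to logarithms. It is due to Arias-Castro and Rodríguez-Casal [3] for $D=2$, and to Aaron, Cholaquidis and Fraiman [1] for all $D$. For models with observations on both sides of the boundary, see [7] and the survey in [1].

In [3, §6] the exponent $2/3$ is conjectured to be suboptimal. In [1, §6.4] the minimax rate is conjectured to equal the volume rate. Both conjectures draw on work of Kim and Korostelev [11] on binary images; see the remark at the end of Section 4.

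The local form of the problem is the *Poisson boundary model*. One observes a Poisson process on $[0,1]^d\times\mathbb R$ with intensity
$$n\,\mathbf 1\{y\ge g(x)\}.\tag{1}$$
For $d=1$ and Hölder smoothness $\beta\le1$, Reiß and Selk [16] gave unbiased, rate-optimal estimators of linear functionals of $g$. Reiß and Wahl [17] did the same for $\int\Phi(g)$, and pointed out that their approach may fail for $\beta>1$. Last and Molchanov [13] developed a general theory of such hull estimators.

### New results

Let $\|g\|_\beta$ be the Hölder norm. It is the sum of the supremum norms of the derivatives of order at most $\lceil\beta\rceil-1$ and of the seminorm $[g]_\beta$, which is the $(\beta-\lceil\beta\rceil+1)$-Hölder constant of the highest of these derivatives. Thus $\beta=2$ means a Lipschitz gradient. Put $\mathcal H=\{g:\mathbb R^d\to\mathbb R,\ \|g\|_\beta\le L\}$. For integers $d,k\ge1$ and real $\beta>k$, define
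$$r_n(d,k,\beta)=\max\Big\{n^{-\frac{\beta+d/2}{\beta+d}},\ \ n^{-\frac{2(\beta-k)}{\beta+d}\cdot\frac{4\beta+2d-1}{4\beta+d-1}}\Big\}.$$

Let $D=d+1$. A family $\mathcal S$ of nonempty compact subsets of a ball $B(0,R_0)\subset\mathbb R^D$ is a *class of smoothness $\beta$* if the following two conditions hold.

* There are $L,r_0>0$ such that, for all $S\in\mathcal S$ and $z\in\partial S$, the set $S$ coincides in $B(z,r_0)$ with an epigraph $\{y\ge g(x)\}$, $g\in\mathcal H$, in some orthonormal coordinates.
* $\mathcal S$ contains a ball. It also contains all sets obtained from this ball by adding to its local graph a smooth function with small enough $\|\cdot\|_\beta$-norm, supported near a fixed boundary point.

The sets in $B(0,R_0)$ that satisfy the rolling ball condition with a given radius smaller than $R_0$ form a class of smoothness $2$ (see [21]). So do the convex ones among them.

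**Theorem 1.** *Let $D\ge2$, $\beta>1$ and $p\ge1$. For every class $\mathcal S$ of smoothness $\beta$,*
$$\inf_{\hat A}\sup_{S\in\mathcal S}\Big(\mathbb E_S\big|\hat A-|\partial S|\big|^p\Big)^{1/p}\asymp r_n(D-1,1,\beta).$$

Under the rolling ball condition, the exponents of $1/n$ compare as follows.

| Dimension | Previous upper bound | Conjectured | **Minimax** |
|---|---|---|---|
| $2$ | $2/3$ | $5/6$ | $\mathbf{3/4}$ |
| $3$ | $1/2$ | $3/4$ | $\mathbf{11/18}$ |
| $D$ | $\frac2{D+1}$ | $\frac{D+3}{2D+2}$ | $\frac{2(2D+5)}{(D+1)(D+6)}$ |

For every $D\ge2$ the minimax exponent lies strictly between the other two. In the plane, the perimeter can be estimated as fast as the area exactly when $\beta\ge1+\sqrt6/2$.

For the model (1), write $Jg=(D^\alpha g)_{|\alpha|\le k}$ and
$$F(g)=\int\Phi(x,Jg(x))\,dx.$$
Here $\Phi$ is $C^\infty$ and vanishes for $x$ outside a compact set $\Omega\subset(0,1)^d$, which excludes boundary terms such as $\int_0^1g'=g(1)-g(0)$. We write $\partial_\alpha\Phi$ for the derivative of $\Phi$ in the argument $D^\alpha g$.

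**Theorem 2.** *Let $d,k\ge1$, $\beta>k$ and $r_n=r_n(d,k,\beta)$.*

*(a) There is an estimator with $\sup_{g\in\mathcal H}\mathbb E_g(\hat F-F(g))^2\le Cr_n^2$.*

*(b) Let $\|g_0\|_\beta<\infty$ and put*
$$q_x(\xi)=\sum_{|\alpha|=|\alpha'|=k}\partial_\alpha\partial_{\alpha'}\Phi(x,Jg_0(x))\,\xi^{\alpha+\alpha'}.$$
*Suppose that $q_{x_0}$ is not the zero polynomial. Let $O\subset(0,1)^d$ be an open neighbourhood of $x_0$, let $\varepsilon_0>0$, and put $\mathcal G=\{g_0+v:v\in C_c^\infty(O),\ \|v\|_\beta\le\varepsilon_0\}$. Then there is $c>0$ such that, for all large $n$,*
$$\inf_{\hat F}\sup_{g\in\mathcal G}\mathbb P_g\big(|\hat F-F(g)|\ge c\,r_n\big)\ge\tfrac14 .$$

**Theorem 3.** *Let $d\ge1$ and $\beta>0$. Let $\Phi$ and $\partial_y\Phi$ be continuous on $[0,1]^d\times\mathbb R$. In the model (1) there is an estimator of $\int_{[0,1]^d}\Phi(x,g(x))\,dx$ that is unbiased for every $g\in\mathcal H$ and has variance at most $Cn^{-(2\beta+d)/(\beta+d)}$.*

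The rate in Theorem 3 is the optimal one for linear functionals [12, 9]. All our estimators use the parameters of the class. Adaptation and computational efficiency are not addressed.

### Method

We expand $F$ around a pilot estimator and estimate the terms by U-statistics, as in density estimation [5, 6, 10]. For the planar perimeter, the direct version of this scheme gives only $n^{-20/27}$. Three further ideas are needed.

1. The quadratic term can be estimated from pairs of points that are close in the normal direction as well as the tangential one. This gives the new exponent.
2. The size of the local pilot error is unknown. We use random weights that have mean exactly one whenever a cut-off level is too low. This avoids logarithms and gives Theorem 3.
3. For the lower bound, we hide two oscillating fields with equal one-point distributions behind a random affine function.

## 2. Notation and three lemmas

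Constants $C,c$ do not depend on $n$ or on the unknown boundary. Put
$$\sigma=\beta-k,\qquad b=n^{-1/(\beta+d)},\qquad\delta=b^\beta,\qquad\eta=b^{d/(4\beta+d-1)},\qquad h=b\eta.$$
Then
$$n\delta b^d=1,\qquad b^d=\eta^{4\beta+d-1},\qquad b\le\eta\le1,\qquad r_n=\max\{\delta b^{d/2},h^{2\sigma}\}.\tag{2}$$
Let $Q=[-2,2]^d$. A subscript $Q$ on a norm restricts it to $Q$. Estimators may be randomised, since averaging over the randomisation preserves means and does not increase $L^p$ risks.

**Lemma 1.** *The cube $Q$ can be divided into finitely many congruent closed cubes $Q_i$ so that, for all $f\in C^\beta(Q)$,*
$$\|f\|_{\beta,Q}\le C\Big([f]_{\beta,Q}+\max_i\min_{Q_i}|f|\Big).$$

*Proof.* Let $P$ be the Taylor polynomial of $f$ of degree $\lceil\beta\rceil-1$ at the centre of $Q$. Then $\|f-P\|_{\beta,Q}\le C[f]_{\beta,Q}$. On polynomials of this degree all norms are equivalent, and $\sup_Q|\nabla P|\le C\sup_Q|P|$. So if the subdivision is fine enough, $|P|\ge\frac12\sup_Q|P|$ throughout any $Q_i$ containing a maximiser of $|P|$. The claim follows. ∎

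Let $\rho$ be smooth, even and supported in $B(0,1/2)$, with integral one and vanishing moments of orders $1,\dots,\lceil\beta\rceil$. We use the twicing kernel $K=2\rho-\rho*\rho$ (cf. [15]) and write $K_s=s^{-d}K(\cdot/s)$, and likewise $\rho_s$.

**Lemma 2.** *If $G$ is supported in $[-1,1]^d$ and $0<s\le1$, then*
$$\Big|\int G\,(f-K_s*f)\Big|\le Cs^{2\sigma}\|G\|_\sigma\|f\|_{\sigma,Q}.$$

*Proof.* The integral equals $\int(G-\rho_s*G)(f-\rho_s*f)$. The first factor is supported in $[-3/2,3/2]^d$. On that cube Taylor's theorem bounds the factors by $Cs^\sigma\|G\|_\sigma$ and $Cs^\sigma\|f\|_{\sigma,Q}$. ∎

**Lemma 3.** *Let $N$ be a Poisson process whose intensity measure $\mu$ is at most Lebesgue measure. Let $l\le3$, and let $f$ be bounded and supported in $B^l$, where $|B|<\infty$. Let $U$ be the sum of $f$ over ordered $l$-tuples of distinct points of $N$. Then*
$$\mathbb EU=\int f\,d\mu^l,\qquad\mathbb EU^2\le C(1+|B|)^l\,\|f\|_\infty\|f\|_1.$$

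*Proof.* The first statement is the multivariate Mecke formula [14, Theorem 4.4]. For the second, split $U^2$ according to which points the two tuples share, and apply the same formula to each part. Bound the second copy of $f$ by $\|f\|_\infty$. Each point that belongs only to the second tuple then contributes a factor at most $|B|$. ∎

## 3. Upper bounds in the Poisson model

We prove Theorem 2(a), for which we may assume that $n$ is large. After splitting the points at random and replacing $n$ by $n/3$, we have three independent copies $N_1,N_2,N_3$ of the process (1).

Let $\mathcal I=\{j\in\mathbb Z^d:b(j+Q)\subset[0,1]^d\}$, so that $|\mathcal I|\le b^{-d}$. Fix $\chi\in C_c^\infty((-1,1)^d)$ with $\sum_{j\in\mathbb Z^d}\chi(\cdot-j)=1$. For large $n$ we have $\sum_{j\in\mathcal I}\chi(x/b-j)=1$ on the $b$-neighbourhood of $\Omega$.

### Step 1. The pilot

For $f\in\mathcal H$ put
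$$z_{ji}(f)=\min\Big\{\frac{Y-f(X)}\delta:(X,Y)\in N_1,\ X\in b(j+Q_i)\Big\},\qquad Z_j(f)=\max_i|z_{ji}(f)|.$$
By (2), $z_{ji}(g)$ is exponential with rate $|Q_i|$. Fix a sequence in $\mathcal H$ that is dense for the uniform norm on $[0,1]^d$. Let $\hat g$ be its first element satisfying
$$\sum_{j\in\mathcal I}Z_j(\hat g)^8\le1+\inf_{f\in\mathcal H}\sum_{j\in\mathcal I}Z_j(f)^8.$$
Define
$$u=g-\hat g,\qquad u_j(x)=\delta^{-1}u(b(j+x)),\qquad\tau_j=\max_i\min_{Q_i}|u_j|,\qquad M_j=\max\{1,\lceil\tau_j\rceil\}.$$

The difference $z_{ji}(\hat g)-z_{ji}(g)$ lies between $\min_{Q_i}u_j$ and $\max_{Q_i}u_j$, so it is a value of $u_j$ on $Q_i$. Hence $\tau_j\le Z_j(\hat g)+Z_j(g)$. Also $[u_j]_\beta\le2L$. Lemma 1 and the choice of $\hat g$ give
$$\|u_j\|_{\beta,Q}\le C_1M_j,\qquad\mathbb E\sum_{j\in\mathcal I}M_j^8\le Cb^{-d}.\tag{3}$$
Since $\beta>1$, the number $C_1M_j$ bounds both $|u_j|$ and its Lipschitz constant on $Q$.

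Until Step 5 we condition on $N_1$. The *local coordinates* of block $j$ are $(x/b-j,\ (y-\hat g(x))/\delta)$. In these coordinates $N_2$ and $N_3$, restricted to the block, are independent Poisson processes of unit intensity on $\{x\in Q,\ y\ge u_j(x)\}$.

### Step 2. Expansion and smoothing

Expand $\Phi(x,J\hat g+Ju)$ to third order in $Ju$. Then $F(g)-F(\hat g)$ is the sum of a remainder and a fixed number of terms
$$T=\int a(x)\prod_{i=1}^lD^{\alpha_i}u(x)\,dx,\qquad1\le l\le3,\quad|\alpha_i|\le k.$$
Each coefficient $a$ is known, is supported in $\Omega$, and satisfies $\|a\|_\sigma\le C$, because $\hat g\in\mathcal H$. On block $j$ we have $|Ju|\le Cb^\sigma M_j$. So the remainder is at most $Cb^{4\sigma}b^d\sum_jM_j^4$, and $b^{4\sigma}\le h^{2\sigma}$ by (2).

We approximate each term $T$ by $\sum_{j\in\mathcal I}T_j$, where
$$T_j=\int\kappa_j(x_1,\dots,x_l)\,u_j(x_1)\cdots u_j(x_l)\,dx_1\cdots dx_l$$
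and $\kappa_j$ is a known kernel supported in $Q^l$.

*Case $l=1$.* By Lemma 2, replacing $D^\alpha u$ by $K_h*D^\alpha u$ changes $T$ by $O(h^{2\sigma})$. The result is $\int\tilde a\,u$ with $\tilde a=(-1)^{|\alpha|}(D^\alpha K_h)*a$. If $\sigma\ge|\alpha|$, then $\tilde a$ is bounded. Otherwise $|\tilde a|\le Ch^{\sigma-|\alpha|}$, because $D^\alpha K_h$ annihilates the Taylor polynomials of $a$. We take
$$\kappa_j(x)=b^d\delta\,\chi(x)\,\tilde a(b(j+x)),\qquad\text{so that}\quad\|\kappa_j\|_\infty\le Cb^d\delta(1+h^{\sigma-k}).\tag{4}$$

*Case $l=2,3$.* Put $\nu=\sum_i|\alpha_i|\le lk$ and $a_j(x)=\chi(x)a(b(j+x))$. Then $\|a_j\|_\sigma\le C$ and
$$T=\sum_jb^{d+l\beta-\nu}\int a_j\prod_iD^{\alpha_i}u_j.$$
Let $s=\eta$ if $l=2$, and $s=\min\{1,\eta/\sqrt b\}$ if $l=3$. In both cases $b^{l\sigma}s^{2\sigma}\le h^{2\sigma}$.

Replace the factors $D^{\alpha_i}u_j$ by $K_s*D^{\alpha_i}u_j$, one at a time. By Lemma 2 and (3), the $j$th summand changes by at most $Cb^{d+l\sigma}s^{2\sigma}M_j^l\le Cb^dh^{2\sigma}M_j^3$. It becomes $T_j$ with
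$$\kappa_j(x_1,\dots,x_l)=b^{d+l\beta-\nu}\int a_j(x)\prod_i(D^{\alpha_i}K_s)(x-x_i)\,dx.$$
This kernel vanishes unless $|x_i-x_1|\le2s$ for all $i$, and
$$\|\kappa_j\|_\infty\le Cb^{d+l\sigma}s^{-\nu-(l-1)d}.\tag{5}$$

Altogether,
$$\Big|F(g)-F(\hat g)-\sum_T\sum_jT_j\Big|\le Ch^{2\sigma}\Big(1+b^d\sum_jM_j^4\Big).\tag{6}$$

### Step 3. Estimating $T_j$ at a given cut-off level

Fix $T$ and $j$. Let $\omega\in C_c^\infty(\mathbb R)$ equal one on $[-2C_1,2C_1]$. Call $T$ *principal* if $l=2$ and $|\alpha_1|=|\alpha_2|=k$. For integers $t\ge1$ define
$$\Psi_t(y_1,\dots,y_l)=\begin{cases}-\tfrac12(y_1-y_2)^2\;\omega\Big(\dfrac{y_1-y_2}{t\eta}\Big)\,\omega\Big(\dfrac{y_1}t\Big)&\text{if $T$ is principal},\\[2mm]\prod_iy_i\,\omega(y_i/t)&\text{otherwise}.\end{cases}$$
Summing over $l$-tuples of distinct points of $N_3$ in local coordinates, put
$$U_t=(-1)^l\sum\kappa_j(X_1,\dots,X_l)\,(\partial_1\cdots\partial_l\Psi_t)(Y_1,\dots,Y_l).$$
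We claim that
$$\mathbb EU_t=T_j\quad\text{for }t\ge M_j,\qquad\qquad\mathbb EU_t^2\le Ct^6\,b^dr_n^2\quad\text{for all }t\ge1.\tag{7}$$

*The mean.* Integrating each $y_i$ from $u_j(x_i)$ to infinity gives
$$\mathbb EU_t=\int\kappa_j(x_1,\dots,x_l)\,\Psi_t(u_j(x_1),\dots,u_j(x_l))\,dx_1\cdots dx_l.$$
If $t\ge M_j$, then by (3) all the factors $\omega$ equal one on the support of $\kappa_j$. This settles the non-principal case. In the principal case $\int\kappa_j\,dx_1=\int\kappa_j\,dx_2=0$, since $k\ge1$. Hence $-\frac12(u_j(x_1)-u_j(x_2))^2$ and $u_j(x_1)u_j(x_2)$ have the same integral against $\kappa_j$.

*The second moment.* The mixed derivative $\partial_1\cdots\partial_l\Psi_t$ is bounded uniformly in $t$ and $\eta$. It vanishes unless all $|y_i|\le Ct$. In the principal case it also vanishes unless $|y_1-y_2|\le Ct\eta$. Lemma 3 gives
$$\mathbb EU_t^2\le Ct^6\,V,\qquad V=\|\kappa_j\|_\infty^2\,s^{(l-1)d}\times\begin{cases}\eta&\text{if $T$ is principal},\\1&\text{otherwise}.\end{cases}$$
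We check that $V\le Cb^dr_n^2$, using (2), (4) and (5).

* For $l=1$, we have $b^d\delta^2\le r_n^2$. Also $b^d\delta^2\le h^{2\beta}$, so $b^d\delta^2h^{2\sigma-2k}\le h^{4\sigma}$.
* For principal terms, $V\le Cb^{2d+4\sigma}\eta^{-4k-d+1}=Cb^dh^{4\sigma}$. This identity is what determines $\eta$.
* For the other terms with $l=2$, we have $\nu\le2k-1$. So $V\le Cb^{2d+4\sigma}\eta^{-4k-d+2}$, which is smaller.
* For $l=3$, we have $V\le Cb^{2d+6\sigma}s^{-6k-2d}$. Since $b\le\eta$, we have $s\ge\sqrt\eta$. Since $k+1\le2\beta$, it follows that $s^{4\beta+2k+2d}\ge\eta^{2\beta+k+d}\ge b^d$. Hence $V\le Cb^d\,b^{6\sigma}s^{4\sigma}\le Cb^dh^{4\sigma}$.

This proves (7).

### Step 4. Removing the cut-off without bias

The level $M_j$ is unknown. In local coordinates put $A_i^+=Q_i\times[t/2,t]$ and $A_i^-=Q_i\times[-t,-t/2]$. Define
$$W_t=1-\prod_i\mathbf 1\{N_2(A_i^+)>0\}\Big(1-\frac{N_2(A_i^-)}{|A_i^-|}\Big).$$
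The counts appearing here are independent. The weights have three properties.

1. For all $t$, $\mathbb EW_t^2\le C$.
2. If $t<M_j$, then $\mathbb EW_t=1$. Indeed $t<\tau_j$, so on some $Q_i$ either $u_j>t$ throughout or $u_j<-t$ throughout. In the first case $N_2(A_i^+)=0$. In the second case $A_i^-$ lies in the support, so $1-N_2(A_i^-)/|A_i^-|$ has mean zero.
3. If $t>2C_1M_j$, then $\mathbb EW_t^2\le Ce^{-ct}$. Indeed all $A_i^-$ then lie outside the support and all $A_i^+$ lie inside it. So $W_t$ is the indicator that some $A_i^+$ contains no point.

Now set
$$\hat T_j=U_1+\sum_{t\ge1}W_t\,(U_{t+1}-U_t).$$
The weights are independent of the $U_t$. By (7) and properties 1 and 3, the series converges absolutely in $L^2$, and
$$\mathbb E\hat T_j^2\le CM_j^8\,b^dr_n^2.\tag{8}$$
The summands with $t\ge M_j$ have mean zero by (7). The means of the others telescope by property 2. Therefore
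$$\mathbb E\hat T_j=\mathbb EU_{M_j}=T_j.$$

### Step 5. Conclusion

Let $\hat F=F(\hat g)+\sum_T\sum_j\hat T_j$. Given $N_1$, statistics from disjoint blocks are independent, and each block meets a bounded number of others. By (6), (8) and the Cauchy–Schwarz inequality,
$$\mathbb E\big[(\hat F-F(g))^2\,\big|\,N_1\big]\le Cr_n^2\Big(1+b^d\sum_jM_j^8\Big).$$
Taking expectations and using (3) proves Theorem 2(a). ∎

### Proof of Theorem 3

Split the process as before. Take $1/b=\lceil n^{1/(\beta+d)}\rceil$ and $\delta=1/(nb^d)$, so that $b^\beta\le\delta\le Cb^\beta$. Replace $Q$ by $[0,1]^d$, so that the blocks tile the unit cube. Lemma 1, the bounds (3) and the three properties of $W_t$ hold for every $\beta>0$.

Modify $\Phi$ for $|y|>L$ so that $\partial_y\Phi$ is bounded. With $x'=b(j+x)$, put
$$G_j(x,y)=b^d\big[\Phi(x',\hat g(x')+\delta y)-\Phi(x',\hat g(x'))\big],\qquad T_j=\int_QG_j(x,u_j(x))\,dx.$$
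Then $F(g)=F(\hat g)+\sum_jT_j$ exactly.

Let $U_t$ be the sum of $-\partial_y[G_j(x,y)\omega(y/t)]$ over the points of $N_3$ in block $j$. The summand is bounded by $Cb^d\delta$ and vanishes for $|y|>Ct$. So (7) holds with $\delta b^{d/2}$ in place of $r_n$. Steps 4 and 5 give an estimator with conditional mean exactly $F(g)$ and variance at most $C\delta^2b^d$. ∎

## 4. The lower bound in the Poisson model

We use the method of two fuzzy hypotheses [20, §2.7.4] in the following form.

> **(F)** Suppose that two priors on $\mathcal G$ give laws of the data with $\chi^2$-divergence at most $1/4$. Suppose that the prior means of $F$ differ by $\Gamma>0$, and that both prior standard deviations of $F$ are at most $\Gamma/16$. Then every estimator satisfies $\sup_{\mathcal G}\mathbb P_g(|\hat F-F(g)|\ge\Gamma/4)\ge1/4$.

To see this, test between the priors by comparing $\hat F$ with the midpoint of the two means. The total variation distance is at most $1/4$, so the error probabilities sum to at least $3/4$. By Chebyshev's inequality, under each prior $F$ is at distance at least $\Gamma/4$ from its mean with probability at most $1/16$.

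### 4.1 One block

Fix $\varphi\in C_c^\infty((0,1)^d)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[1/4,3/4]^d$. Let $0<\gamma\le1$ and $0<\varepsilon\le\gamma/2$. We build a random function on $[0,1]^d$ from two independent parts.

The first is an affine function $\ell$ whose $d+1$ coefficients are independent and uniform on $[-\gamma/(2d+2),\gamma/(2d+2)]$. Thus $|\ell|\le\gamma/2$.

For the second, place $\lfloor1/(2\eta)\rfloor^d$ non-overlapping *cells* $I=z_I+[0,\eta]^d$ in $[1/4,3/4]^d$. For a frequency $\xi\in\mathbb R^d$, put
$$\psi_{\xi,\theta}(x)=\varphi(x)\cos(\xi\cdot x+\theta),\qquad w(x)=\sum_I\psi_{\xi,\theta_I}\Big(\frac{x-z_I}\eta\Big),$$
where the phases $\theta_I$ are independent and uniform on $[0,2\pi]$. For each single point $x$, the law of $w(x)$ does not depend on $\xi$.

Under the prior $\pi_\xi$, a fair coin chooses between
$$u=-\gamma\varphi\qquad\text{and}\qquad u=\varphi\ell+\varepsilon w.$$
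In both cases $u\ge-\gamma\varphi$. Let $P_u$ be the law of the unit-intensity Poisson process on $\{x\in[0,1]^d,\ y\ge u(x)\}$, and let $P^\xi=\int P_u\,\pi_\xi(du)$.

**Lemma 4.** *We have $\chi^2(P^\xi,P^0)\le C\varepsilon^4\eta^{d-1}$, where $C$ depends only on $d$, $\gamma$ and $\xi$.*

*Proof.* Let $P_*=P_{-\gamma\varphi}$. For $u\ge-\gamma\varphi$, the density of $P_u$ with respect to $P_*$ is
$$\Lambda_u=e^{\int(u+\gamma\varphi)}\,\mathbf 1\{\text{no point lies below }u\}.$$
Consequently
$$\mathbb E_*[\Lambda_u\Lambda_{u'}]=\exp\int\big(\min(u,u')+\gamma\varphi\big).\tag{9}$$

Let $u=\varphi\ell+\varepsilon w$ and $u'=\varphi\ell'+\varepsilon w'$ be independent, where each of $w,w'$ has frequency either $\xi$ or $0$. For a quantity depending on these two frequencies, let $\Delta$ denote its value when $w$ has frequency $\xi$ minus its value when $w$ has frequency $0$. Define $\Delta'$ in the same way for $w'$. Since $dP^0/dP_*\ge1/2$, formula (9) gives
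$$\chi^2(P^\xi,P^0)\le C\,\Delta\Delta'\,\mathbb E\exp\int\min(u,u').\tag{10}$$

Condition on $\ell,\ell'$, and write $\mathsf E$ for expectation over the phases. For $x$ in a cell, put
$$R(x)=\min(\ell+\varepsilon w,\ \ell'+\varepsilon w')(x)-\min(\ell,\ell')(x).$$
Let $H_I=\int_IR$ and $G_I=\mathsf Ee^{H_I}$. Then $|R|\le\varepsilon$ and $|H_I|\le\varepsilon\eta^d$. By independence of the cells,
$$\mathsf E\exp\int\min(u,u')=e^{\int\varphi\min(\ell,\ell')}\prod_IG_I.$$

Each $G_I$ has four values, indexed by the two frequencies. Interpolate them bilinearly on $[0,1]^2$ and integrate the mixed derivative of the product. Every partial product is at most $e$, so
$$\Big|\Delta\Delta'\prod_IG_I\Big|\le e\sum_I|\Delta\Delta'G_I|+e\Big(\sum_I\max|\Delta G_I|\Big)\Big(\sum_I\max|\Delta'G_I|\Big).\tag{11}$$
The maxima are over the remaining frequency. We use the following fact repeatedly.

> $(*)$ An expectation that involves $w$ only through its value at one point is annihilated by $\Delta$. The same holds for $w'$ and $\Delta'$.

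By $(*)$, $\Delta\mathsf EH_I=\Delta'\mathsf EH_I=0$. Hence $|\Delta G_I|$ and $|\Delta'G_I|$ are at most $C\varepsilon^2\eta^{2d}$. There are at most $\eta^{-d}$ cells, so the last term of (11) is at most $C\varepsilon^4\eta^{2d}$. Moreover,
$$\Delta\Delta'G_I=\tfrac12\Delta\Delta'\mathsf EH_I^2+\tfrac16\Delta\Delta'\mathsf EH_I^3+O(\varepsilon^4\eta^{4d}).\tag{12}$$

Call $x$ *critical* if $|\ell(x)-\ell'(x)|\le2\varepsilon$. At a non-critical point, $R(x)$ equals either $\varepsilon w(x)$ or $\varepsilon w'(x)$, and which one is determined by $\ell,\ell'$. With respect to the randomness of $\ell,\ell'$,
$$\mathbb P(x\text{ is critical})\le C\varepsilon,\qquad\mathbb P(x\text{ and }x'\text{ are critical})\le\frac{C\varepsilon^2}{|x-x'|}.\tag{13}$$
Indeed, given $\ell'$ and the slope of $\ell$, criticality of $x$ confines the intercept of $\ell$ to an interval of length $4\varepsilon$. Criticality of both points also confines the slope of $\ell$ in the direction $x-x'$ to an interval of length $8\varepsilon/|x-x'|$.

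*The cubic term.* If none of $x_1,x_2,x_3$ is critical, then one of $w,w'$ occurs at most once in $R(x_1)R(x_2)R(x_3)$. By $(*)$, the expectation of this product is annihilated by $\Delta\Delta'$. In the other cases we bound the product by $\varepsilon^3$. Averaging over $\ell,\ell'$ with (13) gives
$$\mathbb E\,|\Delta\Delta'\mathsf EH_I^3|\le C\varepsilon^4\eta^{3d}.$$

*The quadratic term.* If $x'$ is not critical, then one of $w,w'$ enters $R(x)R(x')$ only through its value at $x$. By $(*)$ and symmetry, $\Delta\Delta'\mathsf E[R(x)R(x')]=0$ unless both points are critical.

For $x,x'\in I$, couple the two versions of $w$ by shifting the phase so that their values at $x$ agree. Their values at $x'$ then differ by at most $|\xi||x-x'|/\eta$. Since $R(x')$ is $\varepsilon$-Lipschitz in $w(x')$,
$$\big|\Delta\Delta'\mathsf E[R(x)R(x')]\big|\le C\varepsilon^2\,\frac{|x-x'|}\eta\,\mathbf 1\{x\text{ and }x'\text{ are critical}\}.$$
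Averaging with (13) and integrating over $I\times I$ gives
$$\mathbb E\,|\Delta\Delta'\mathsf EH_I^2|\le C\varepsilon^4\eta^{2d-1}.$$

Sum (12) over the cells and insert the result into (11) and (10). ∎

### 4.2 Proof of Theorem 2(b)

Both $\delta b^{d/2}$ and $h^{2\sigma}$ are powers of $n$, so one of the following two cases holds.

**Case 1: $\delta b^{d/2}=o(h^{2\sigma})$.**

*The priors.* Define
$$\mathcal Q_z(\xi)=\sum_{|\alpha|=|\alpha'|=k}\partial_\alpha\partial_{\alpha'}\Phi(z,Jg_0(z))\ \mathbb E_\theta\int D^\alpha\psi_{\xi,\theta}\,D^{\alpha'}\psi_{\xi,\theta}.$$
By the Leibniz rule,
$$\mathcal Q_z(\xi)=\tfrac12q_z(\xi)\int\varphi^2+O\big((1+|\xi|)^{2k-1}\big).$$
So we can fix $\xi$ with $\mathcal Q_{x_0}(\xi)\ne\mathcal Q_{x_0}(0)$. By continuity there is a cube $O'\subset O$ on which $\mathcal Q_z(\xi)-\mathcal Q_z(0)$ has constant sign and is bounded away from zero.

Place $m\asymp b^{-d}$ non-overlapping blocks $x_j+[0,b]^d$ in $O'$. Take $\varepsilon=c_1\eta^\beta$ and
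$$g=g_0+\sum_{j=1}^mv_j,\qquad v_j(x)=\delta\,u_j\Big(\frac{x-x_j}b\Big).$$
Here the $u_j$ are independent, with law $\pi_\xi$ under the first prior and $\pi_0$ under the second.

Write $\sum_jv_j=v^{\rm c}+v^{\rm f}$, where the fine part $v^{\rm f}$ collects the terms coming from $\varepsilon w$. On a cell with corner $z$ in the original coordinates, $v^{\rm f}$ equals either $0$ or $c_1h^\beta\psi_{\xi,\theta}((x-z)/h)$, with $\xi$ replaced by $0$ under the second prior. For $|\alpha|\le\lceil\beta\rceil$,
$$|D^\alpha v^{\rm c}|\le C\gamma\, b^{\beta-|\alpha|},\qquad|D^\alpha v^{\rm f}|\le Cc_1h^{\beta-|\alpha|}.\tag{14}$$
Thus $\|g-g_0\|_\beta\le C(\gamma+c_1)$, and $g\in\mathcal G$ if $\gamma$ and $c_1$ are small. Fix such a $\gamma$.

*The divergence.* The map $(x,y)\mapsto((x-x_j)/b,\ (y-g_0(x))/\delta)$ turns the data over block $j$ into a process with law $P_{u_j}$. The data outside the blocks have the same law under both priors. By Lemma 4 and (2),
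$$1+\chi^2\le\big(1+Cc_1^4\eta^{4\beta+d-1}\big)^m\le e^{Cc_1^4}.$$
Fix $c_1$ so small that $\chi^2\le1/4$.

*The means.* Condition on the coins and the affine functions, and expand $F$ around $g_0+v^{\rm c}$. The zeroth-order term has the same law under both priors. The first-order term has mean zero, since $\mathbb E_\theta\psi_{\xi,\theta}=0$.

By (14), the Hessian in the second-order remainder converges uniformly to its value at $Jg_0$. Terms containing a derivative of $v^{\rm f}$ of order less than $k$ contribute $o(h^{2\sigma})$. Each cell carries a fine part with probability $1/2$. Summing over the $\asymp h^{-d}$ cells, the difference of the prior means of $F$ is
$$\tfrac14c_1^2\,h^{2\sigma+d}\sum_z\big(\mathcal Q_z(\xi)-\mathcal Q_z(0)\big)+o(h^{2\sigma}).$$
Its absolute value is $\Gamma\asymp h^{2\sigma}$.

*The variances.* The $v_j$ have disjoint supports. So $F(g)-F(g_0)$ is the sum of the independent variables
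$$F(g_0+v_j)-F(g_0)=\sum_{|\alpha|\le k}\int a_\alpha D^\alpha v_j+O(b^{d+2\sigma}),\tag{15}$$
where $a_\alpha=\partial_\alpha\Phi(\cdot,Jg_0)\in C^\sigma$. The function $D^\alpha v_j$ is orthogonal to polynomials of degree less than $|\alpha|$. Subtracting a Taylor polynomial from $a_\alpha$ therefore gives
$$\Big|\int a_\alpha D^\alpha v_j\Big|\le Cb^{d+\beta-|\alpha|+\min(\sigma,|\alpha|)}\le Cb^d(\delta+b^{2\sigma}).$$
Both prior standard deviations are thus at most $Cb^{d/2}(\delta+b^{2\sigma})$. This is $o(h^{2\sigma})$, by the case assumption and because $b^{d/2}\le\eta^{2\beta}=o(\eta^{2\sigma})$. Now (F) applies.

**Case 2: $h^{2\sigma}\le\delta b^{d/2}$.**

Here we use Bernoulli priors, as in [17]. Since $b^{2\sigma+d/2}=o(h^{2\sigma})$, we have $b^{2\sigma}=o(\delta)$, which means $\sigma>k$. So for $g_1\in\mathcal G$ the first variation
$$\mathcal E_{g_1}=\sum_{|\alpha|\le k}(-1)^{|\alpha|}D^\alpha\big[\partial_\alpha\Phi(\cdot,Jg_1)\big]$$
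is a continuous function.

We first find $g_1$ for which it does not vanish identically on $O$. Choose a direction in which $q_{x_0}\ne0$. Choose $0\ne\zeta\in C_c^\infty(O)$ such that $q_x$ keeps its sign in that direction for $x\in\operatorname{supp}\zeta$. For $v=\zeta\cos(\xi\cdot x+\theta)$,
$$\mathbb E_\theta\,\frac{d^2}{dt^2}F(g_0+tv)\Big|_{t=0}=\tfrac12\int\zeta^2q_x(\xi)\,dx+O\big((1+|\xi|)^{2k-1}\big).$$
This is non-zero for large $\xi$ in the chosen direction. Hence, for some $\theta$ and some arbitrarily small $t$, the function $g_1=g_0+tv$ satisfies $\int\mathcal E_{g_1}v\ne0$.

Fix such a $g_1$ with $\|g_1-g_0\|_\beta\le\varepsilon_0/2$. Fix a cube in $O$ on which $\mathcal E_{g_1}$ stays within ten per cent of a non-zero constant. Place $m\asymp b^{-d}$ blocks in this cube, and let
$$g=g_1+\sum_jB_jv_j,\qquad v_j=-\gamma\delta\,\varphi\big((\cdot-x_j)/b\big).$$
The $B_j$ are independent Bernoulli variables, with parameter $1/2$ under one prior and $1/2+16/\sqrt m$ under the other.

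By (9), the divergence for one block is at most $(512/m)(e^\gamma-1)$. So for small $\gamma$ the total divergence is at most $1/4$, and $g\in\mathcal G$.

Apply (15) at $g_1$ and integrate by parts. For large $n$, the increments $F(g_1+v_j)-F(g_1)$ have the same sign and have absolute values in $[f,2f]$ for some $f\asymp\delta b^d$. The prior means of $F$ therefore differ by at least $16\sqrt m\,f$, and the standard deviations are at most $\sqrt m\,f$. Since $\sqrt m\,f\asymp\delta b^{d/2}$, (F) completes the proof. ∎

**Remark (noisy images).** Suppose instead that the points of a homogeneous Poisson process, in a box containing the graphs, carry the labels $\mathbf 1\{y\ge g(x)\}$, each flipped independently with probability $\varpi\in(0,1/2)$. Then (9) holds with its exponent multiplied by $(1-2\varpi)^2/(\varpi(1-\varpi))$. The proof used the model only through (9) and the independence of the blocks, so Theorem 2(b) holds in this model too.

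According to [3], Kim and Korostelev [11] obtain the rate $n^{-5/6}$, up to logarithms, for boundary length in a binary image model. I know [11] only through the accounts in [1, 3] and have not checked its hypotheses. In the model just described, that rate cannot hold uniformly over a Hölder ball with $\beta=2$.

## 5. Proof of Theorem 1

Write $r_n=r_n(d,1,\beta)=n^{-a}$.

### 5.1 Lower bound

Near the distinguished boundary point, the ball in $\mathcal S$ is the epigraph of a smooth function $g_0$ inside a box. After a dilation, the base of the box is $[0,1]^d$. For small $O$ and $\varepsilon_0$, each $g\in\mathcal G$ defines a set $S_g\in\mathcal S$, and
$$|\partial S_g|=\text{const}+\int\zeta(x)\sqrt{1+|\nabla g|^2}\,dx.$$
Here $\zeta\in C_c^\infty((0,1)^d)$ equals one on $O$. The Hessian of $p\mapsto\sqrt{1+|p|^2}$ is positive definite, so Theorem 2(b) applies.

The set $S_g$ is known outside the box. So from the model (1) with intensity $Cn$ one can simulate a Poisson process of intensity $Cn$ on $S_g$. If $C$ is large, this process has at least $n$ points with probability tending to one, uniformly in $g$. On that event, $n$ of its points chosen at random form an independent uniform sample from $S_g$.

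Hence, for large $n$, every estimator from such a sample errs by at least $cr_n$ with probability at least $1/5$ for some $S_g$. This gives the lower bound for every $p\ge1$.

### 5.2 Upper bound

We must find charts and deal with the unknown intensity $n/|S|$. Let $d_H$ denote Hausdorff distance. The local graph condition gives the following bounds, uniformly over $\mathcal S$ and for small $s$:

* $|\partial S|\le C$;
* the $s$-neighbourhood of $\partial S$ has volume at most $Cs$;
* $|S\cap B(z,s)|\ge cs^D$ for $z\in S$.

**Lemma 5.** *There are $\epsilon_*,L'>0$ with the following property. For each $S_0\in\mathcal S$ there are finitely many rotated cubes, and smooth functions $\zeta_i$ compactly supported in their interiors, such that every $S\in\mathcal S$ with $d_H(S,S_0)\le\epsilon\le\epsilon_*$ satisfies:*

*(i) $S\triangle S_0$ lies within distance $5\epsilon$ of $\partial S_0$;*

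*(ii) $\sum_i\zeta_i=1$ on $\partial S$, and in each cube $S$ is the epigraph of a function with $\|\cdot\|_\beta$-norm at most $L'$.*

*Proof.* Since $\beta>1$, the inner unit normals $\mathbf n$ of the sets in $\mathcal S$ have a common modulus of continuity. So for $z\in\partial S$, the set $S$ agrees in $B(z,s)$ with its tangent half-space outside a slab of width $o(s)$, uniformly as $s\to0$.

If $z\in\partial S$, then some point of $S_0$ is within $\epsilon$ of $z$. The point $z-4\epsilon\mathbf n(z)$ is more than $\epsilon$ away from $S$, so it is not in $S_0$. Thus $\partial S$ lies within $4\epsilon$ of $\partial S_0$, and conversely. Every point of $S\triangle S_0$ is within $\epsilon$ of one of the two boundaries, which proves (i).

Comparing the tangent half-spaces at scale $\sqrt\epsilon$ shows that the normals of $S$ and $S_0$, at points at most $4\epsilon$ apart, differ by $o(1)$ uniformly as $\epsilon\to0$.

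Take cubes of a small fixed side $s_0$, centred at the points of a finite $(s_0/10)$-net of $\partial S_0$, with vertical axis along the inner normal at the centre. Then take $\epsilon_*$ small in terms of $s_0$. In each cube, the inner normal of $S$ is within $45^\circ$ of the vertical. By (i), the top face lies in $S$ and the bottom face lies outside $S$. Every vertical segment therefore crosses $\partial S$ exactly once.

The implicit function theorem bounds the Hölder norm of the resulting graph function, which extends to $\mathbb R^d$ with a comparable norm. Finally, choose the $\zeta_i$ subordinate to the interiors of the cubes, with sum one on the closed $4\epsilon_*$-neighbourhood of $\partial S_0$. ∎

Fix a small $\epsilon\le\epsilon_*$. Split the sample into three parts of size $n'=\lfloor n/3\rfloor$.

**Charts.** The family $\mathcal S$ is totally bounded for $d_H$. Fix a finite $(\epsilon/4)$-net in it, and let $S_0$ be an element of the net closest to the first subsample. With probability tending to one uniformly, this subsample is $(\epsilon/4)$-dense in $S$, and then $d_H(S,S_0)\le\epsilon$. We condition on such an $S_0$.

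**Intensity.** We use a ratio estimate of the volume, as in [2]. Let $S^-$ be the set of points of $S_0$ at distance more than $5\epsilon$ from $\partial S_0$. By Lemma 5(i), $S^-\subset S$ and $|S^-|/|S|\ge1-C\epsilon$. Let $\hat p$ be the fraction of the second subsample in $S^-$, and put $\hat v=|S^-|/\max(\hat p,1/2)$. The binomial variance gives
$$\mathbb E\big|\hat v-|S|\big|\le C\sqrt{\epsilon/n},$$
with $C$ independent of $\epsilon$.

Let $\lambda=n'/(4|B(0,R_0)|)$, so that $\lambda\hat v\le n'/2$. Draw $N\sim\mathrm{Poisson}(\lambda\hat v)$ and keep the first $\min(N,n')$ points of the third subsample. The total variation distance between Poisson laws with means $\mu,\mu'$ is at most $|\sqrt\mu-\sqrt{\mu'}|$. So the law of the retained points is within total variation distance
$$\mathbb P(N>n')+C\sqrt\lambda\ \mathbb E\big|\hat v-|S|\big|\le o(1)+C\sqrt\epsilon$$
of a Poisson process on $S$ with the *known* intensity $\lambda\asymp n$. Fix $\epsilon$ so that $C\sqrt\epsilon\le1/10$.

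**Estimation.** By Lemma 5(ii),
$$|\partial S|=\sum_i\int\zeta_i(x,g_i(x))\sqrt{1+|\nabla g_i(x)|^2}\,dx,$$
where $g_i$ is the graph function in the $i$th cube. Given an exact Poisson process on $S$, restrict it to this cube and add simulated points above the top face. After rescaling, this is the model (1).

Theorem 2(a) estimates each summand with mean squared error at most $Cr_n^2$. The constant is uniform because only finitely many sets $S_0$ occur. Apply the sum of these estimators to the retained points. By Chebyshev's inequality, we obtain an estimator $\tilde A_n$ with
$$\sup_{S\in\mathcal S}\mathbb P_S\big(\big|\tilde A_n-|\partial S|\big|>C_2n^{-a}\big)\le\tfrac14\tag{16}$$
for all large $n$. Since $|\partial S|$ is bounded, we may enlarge $C_2$ and take $\tilde A_n=0$ for small $n$. Then (16) holds for all $n\ge1$.

**Moments.** We use the interval method of [8]. For $1\le j\le n$, split the sample into $j$ groups of size $\lfloor n/j\rfloor$ and take a median of the $j$ resulting estimates. Let $I_j$ be the closed interval of radius $C_2(2j/n)^a$ around this median. By (16) and Hoeffding's inequality, $I_j$ misses $|\partial S|$ with probability at most $e^{-j/8}$.

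Let $\hat\jmath$ be the smallest $j$ for which $I_j\cap\dots\cap I_n$ is nonempty. Let $\hat A$ be the midpoint of that intersection, projected onto $[0,\sup_{\mathcal S}|\partial S|]$. If $I_j,\dots,I_n$ all contain $|\partial S|$, then $\hat\jmath\le j$ and the midpoint lies in $I_j$. Hence
$$\mathbb P_S\big(\big|\hat A-|\partial S|\big|>2C_2(2j/n)^a\big)\le Ce^{-j/8},\qquad1\le j\le n.$$
The error is also bounded. Summing over $j$ gives $\mathbb E_S\big|\hat A-|\partial S|\big|^p\le C_p\,n^{-ap}$ for every $p\ge1$. ∎

## References

1. C. Aaron, A. Cholaquidis, R. Fraiman. Estimation of surface area. *Electron. J. Stat.* 16 (2022). arXiv:2007.08484.
2. E. Arias-Castro, B. Pateiro-López, A. Rodríguez-Casal. Minimax estimation of the volume of a set under the rolling ball condition. *J. Amer. Statist. Assoc.* 114 (2019). arXiv:1605.01333.
3. E. Arias-Castro, A. Rodríguez-Casal. On estimating the perimeter using the alpha-shape. *Ann. Inst. H. Poincaré Probab. Statist.* 53 (2017). arXiv:1507.00065.
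4. N. Baldin, M. Reiß. Unbiased estimation of the volume of a convex body. *Stochastic Process. Appl.* 126 (2016).
5. P. Bickel, Y. Ritov. Estimating integrated squared density derivatives: sharp best order of convergence estimates. *Sankhyā A* 50 (1988).
6. L. Birgé, P. Massart. Estimation of integral functionals of a density. *Ann. Statist.* 23 (1995).
7. A. Cuevas, R. Fraiman, A. Rodríguez-Casal. A nonparametric approach to the estimation of lengths and surface areas. *Ann. Statist.* 35 (2007).
8. L. Devroye, M. Lerasle, G. Lugosi, R. Oliveira. Sub-Gaussian mean estimators. *Ann. Statist.* 44 (2016).
9. G. Gayraud. Estimation of functionals of density support. *Math. Methods Statist.* 6 (1997).
10. G. Kerkyacharian, D. Picard. Estimating nonquadratic functionals of a density using Haar wavelets. *Ann. Statist.* 24 (1996).
11. J.-C. Kim, A. Korostelev. Estimation of smooth functionals in image models. *Math. Methods Statist.* 9 (2000).
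12. A. Korostelev, A. Tsybakov. *Minimax Theory of Image Reconstruction.* Springer, 1993.
13. G. Last, I. Molchanov. Poisson hulls. arXiv:2212.02150.
14. G. Last, M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2017.
15. W. Newey, F. Hsieh, J. Robins. Twicing kernels and a small bias property of semiparametric estimators. *Econometrica* 72 (2004).
16. M. Reiß, L. Selk. Efficient estimation of functionals in nonparametric boundary models. *Bernoulli* 23 (2017).
17. M. Reiß, M. Wahl. Functional estimation and hypothesis testing in nonparametric boundary models. *Bernoulli* 25 (2019). arXiv:1708.02854.
18. A. Rényi, R. Sulanke. Über die konvexe Hülle von n zufällig gewählten Punkten II. *Z. Wahrsch. Verw. Gebiete* 3 (1964).
19. C.-H. Rhee, P. Glynn. Unbiased estimation with square root convergence for SDE models. *Oper. Res.* 63 (2015). (Source of the idea of randomly weighted telescoping sums, used in Section 3, Step 4 with different weights.)
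20. A. Tsybakov. *Introduction to Nonparametric Estimation.* Springer, 2009.
21. G. Walther. On a generalization of Blaschke's rolling theorem and the smoothing of surfaces. *Math. Methods Appl. Sci.* 22 (1999).
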